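\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\D}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\bord}{\partial_\infty}
\newcommand{\Hil}{\mathsf H}
\newcommand{\bb}{\mathsf b}
\newcommand{\cc}{\mathsf c}
\newcommand{\RR}{\mathsf R}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathscr F}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Prob}{Prob}

\newtheorem*{teoA}{Theorem A}
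\newtheorem*{teoB}{Theorem B}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\title[Entropy, dimension and rigidity]{Entropy, dimension and rigidity for linear groups that are convex at one point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sambarino bounded the spectral entropy of a convex representation of a hyperbolic group in terms of the H\"older exponent of its boundary map. We prove the bound $h\leq\max\{D,2D-d+2\}$, where $D$ is the Hausdorff dimension of the conical limit set, for every irreducible discrete subgroup of $\PGL(d,\R)$ that satisfies the convexity condition at a single limit point. The group need not be hyperbolic or finitely generated, and need not preserve a convex set. For groups of divergence type we determine when equality holds. If $D<d-2$, or if a properly convex domain is preserved, it holds only for subgroups of $\PO(1,d-1)$. Examples show that neither the convex point nor the divergence can be dispensed with.
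\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be a non-elementary convex cocompact group of isometries of a $\CAT(-1)$ space, and let $h_\G$ be the Hausdorff dimension of $\bord\G$ for a visual metric. Fix $d\geq3$. Sambarino \cite{S} calls a representation $\rho:\G\to\PGL(d,\R)$ \emph{convex} when there are equivariant H\"older maps $\xi$ and $\xi^*$, from $\bord\G$ to $\P(\R^d)$ and to its dual, with $\xi(y)\not\subset\ker\xi^*(x)$ for $x\neq y$.

We always lift elements of $\PGL(d,\R)$ with determinant $\pm1$. Let $\lambda_1\geq\dots\geq\lambda_d$ be the logarithms of the moduli of the eigenvalues. The \emph{spectral entropy} $h_\rho$ is the exponential growth rate of the number of conjugacy classes with $\lambda_1(\rho\g)\leq t$. The \emph{Hilbert entropy} $\Hil_\rho$ is defined in the same way from $(\lambda_1-\lambda_d)/2$. The main theorem of \cite{S} says that, for $\rho$ irreducible and $\xi$ $\alpha$-H\"older,
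\begin{equation}\label{eq:S}
h_\rho\leq h_\G/\alpha\quad\text{and}\quad\Hil_\rho\leq h_\G/\alpha .
\end{equation}

One always has $\dim_H\xi(\bord\G)\leq h_\G/\alpha$, so a bound for the entropy by $\dim_H\xi(\bord\G)$ would be stronger than \eqref{eq:S}. Such a bound no longer refers to a $\CAT(-1)$ space, and one may ask for it when the group is not hyperbolic.

The closest earlier result is due to Glorieux, Monclair and Tholozan \cite{GMT}. If $\rho$ preserves a properly convex domain, they prove that $\Hil_\rho$ is at most the dimension of the larger set $(\xi,\xi^*)(\bord\G)$. Without such a domain they lose a factor $2$; see also Dey--Kim--Oh \cite{DKO}. They leave the inequality for $\xi$ alone open. Pozzetti, Sambarino and Wienhard \cite{PSW} obtain it when $\xi(\bord\G)$ is a Lipschitz manifold, under a further irreducibility assumption. The best exponent $\alpha$ in \eqref{eq:S} was computed by Tsouvalas \cite{Ts}.

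We will keep only one feature of convex representations, and require it at only one point. Let $\D<\PGL(d,\R)$ be an irreducible discrete group containing a proximal element. Its \emph{limit set} $\Lambda\subset\P(\R^d)$ is the closure of the set of attracting lines of proximal elements. Likewise $\Lambda^*\subset\P((\R^d)^*)$ is the closure of the set of their repelling hyperplanes. We identify points of projective spaces with unit vectors when the sign is irrelevant.

\begin{defi}
The group $\D$ is \emph{convex at} $x\in\Lambda$ if there is $x^*\in\Lambda^*$ such that
$$\{y\in\Lambda:x^*(y)=0\}=\{x\}\quad\text{and}\quad\{y^*\in\Lambda^*:y^*(x)=0\}=\{x^*\}.$$
\end{defi}

Let $h_\D$ and $\Hil_\D$ be the critical exponents of
$$\sum_{\g\in\D}\|\g\|^{-s}\quad\text{and}\quad\sum_{\g\in\D}\big(\|\g\|\,\|\g^{-1}\|\big)^{-s/2}.$$
By the Cauchy--Schwarz inequality the second series is at most the first, so $\Hil_\D\leq h_\D$. The \emph{conical limit set} $\Lambda_c$ consists of those $x\in\Lambda$ for which $\|\g\|\,\|\g^{-1}x\|$ is bounded on some infinite subset of $\D$.

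\begin{teoA}
Let $\D<\PGL(d,\R)$, $d\geq3$, be an irreducible discrete group that is convex at some point, and let $D=\dim_H\Lambda_c$. Then
$$\Hil_\D\leq h_\D\leq\max\{D,\,2D-d+2\}.$$
Moreover $h_\D\leq D$, unless $D>d-2$ and the Zariski closure of $\D$ has Lie algebra $\mathfrak{sl}(d,\R)$ or $\mathfrak{sp}(d,\R)$.
\end{teoA}

For a convex representation outside this exception we get
$$\Hil_\rho\leq h_\rho\leq\dim_H\xi(\bord\G)\leq h_\G/\alpha,$$
which refines \eqref{eq:S}. In the exceptional range the inequality $h_\D\leq D$ can fail (\S\ref{ss:sharp}). There Theorem A complements \eqref{eq:S}, and we do not claim that it implies it.

\section{Examples}

Say that $\D$ is of \emph{divergence type} if $\sum\|\g\|^{-h_\D}=\infty$.

\subsection{Convex representations and transverse groups}\label{ss:anosov}
An irreducible convex representation $\rho$ is projective Anosov \cite{GW}. Its image $\D$ is convex at every point of $\Lambda=\Lambda_c=\xi(\bord\G)$, and $h_\D=h_\rho$, $\Hil_\D=\Hil_\rho$ \cite[\S2]{GMT}. More generally, irreducible projective transverse groups are convex at every limit point. Among them, the Anosov and the relatively Anosov groups are of divergence type \cite{CZZ}.

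\subsection{Automorphisms of convex domains}\label{ss:domain}
Let $\D$ preserve a properly convex open set $\Omega$. Then $\Lambda\subset\partial\Omega$, so $D\leq d-2$. The elements of $\Lambda^*$ are supporting hyperplanes, and the series defining $\Hil_\D$ is comparable to the Poincar\'e series of the Hilbert metric.

The group has \emph{rank one} \cite{Is,Bl} if it contains a biproximal element whose attracting and repelling points are $C^1$ points of $\partial\Omega$ that lie on no segment of $\partial\Omega$. It is then convex at these two points. This class includes non-hyperbolic groups that divide non-strictly convex domains. If a non-elementary rank one group acts convex cocompactly on $\Omega$, the Poincar\'e series of the Hilbert metric diverges at $\Hil_\D$ \cite{Bl}.

\subsection{The two branches of the bound}\label{ss:sharp}
Non-elementary discrete subgroups of $\PO(1,d-1)$ satisfy $h_\D=D$ (Bishop--Jones \cite{BJ}).

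Now let $d=3$ and take the sum of a cocompact Fuchsian representation in $\SL(2,\R)$ with the trivial one. Its entropy is $2$. Li, Pan and Xu \cite{LPX} show that its small irreducible deformations have $D$ close to $3/2$. For them $h_\D>D$, and both sides of $h_\D\leq 2D-1$ tend to $2$.

\subsection{Lattices}
Let $\SL(n,\mathbb Z)$, $n\geq3$, act on symmetric matrices. This action is irreducible and preserves a properly convex domain. It has $h_\D=n(n-1)/2$, whereas $\dim\Lambda=n-1\leq d-2$. So Theorem A is false without a convex point.

\section{Rigidity statements}

\begin{teoB}
Let $\D$ be as in Theorem A and of divergence type. Then $h_\D=\max\{D,2D-d+2\}$ if and only if one of the following holds:
\begin{itemize}
\item[(i)] $\D$ is conjugate into $\PO(1,d-1)$;
\item[(ii)] $D\geq d-2$ and $\D$ preserves a symplectic form up to scalars;
\item[(iii)] $D=d-1$.
\end{itemize}
\end{teoB}

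We do not decide which groups fall under (ii) or (iii). Both cases disappear in the presence of a convex domain.

\begin{cor}\label{cor:domain}
Let $\D$ be an irreducible discrete rank one group of automorphisms of a properly convex domain. Then $\Hil_\D\leq h_\D\leq\dim_H\Lambda_c$. If one of the two exponents equals $\dim_H\Lambda_c$ and its series diverges there, then $\D$ is conjugate into $\PO(1,d-1)$.
\end{cor}

For the Hilbert entropy, with $d-2$ in place of $\dim_H\Lambda_c$, the inequality is due to Crampon \cite{Cr} and Tholozan \cite{Th}. Its equality case was treated in \cite{Cr,BMZ} for cocompact actions and in \cite{Z} for Anosov groups.

\begin{cor}\label{cor:convex}
Let $\rho$ be an irreducible convex representation that preserves a properly convex domain, or satisfies $\dim_H\xi(\bord\G)<d-2$. Then $\Hil_\rho\leq h_\rho<\dim_H\xi(\bord\G)$, unless $\rho$ is conjugate into $\PO(1,d-1)$.
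\end{cor}

This special case contains, for irreducible groups, the rigidity conjectured in \cite[\S1.2]{GMT}. Kim and Zimmer \cite{KZ} proved rigidity for the Hilbert entropy when the limit set is a Lipschitz $p$-manifold and the action on $\wedge^{p+1}\R^d$ is strongly irreducible. For Hitchin representations the stronger bound $h_\rho\leq2/(d-1)$ is known \cite{PS}.

The divergence assumption in Theorem B is needed.

\begin{prop}\label{prop:example}
For every $d\geq3$ there is an irreducible discrete subgroup of $\PGL(d,\R)$ that is convex at a point, satisfies $h_\D=D<d-2$, and is not conjugate into $\PO(1,d-1)$.
\end{prop}

Equality in \eqref{eq:S} is analysed in \cite{S} for $\G$ acting on a real hyperbolic space. One of our algebraic lemmas gives a short answer for every $\CAT(-1)$ space. Let $\alpha_\rho$ be the supremum of the H\"older exponents of $\xi$, and let $|\g|$ be the translation length of $\g$.

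\begin{prop}\label{prop:cat}
Let $\rho$ be irreducible and convex. If $\alpha_\rho h_\rho=h_\G$ or $\alpha_\rho\Hil_\rho=h_\G$, then $\rho$ is conjugate into $\PO(1,d-1)$ and $\lambda_1(\rho\g)=\alpha_\rho|\g|$ for all $\g\in\G$.
\end{prop}

\subsection{The method and its sources}
Section \ref{s:schottky} builds random walks on free subsemigroups of $\D$, in the manner of \cite{AMS,Be,BJ}. For groups of divergence type we lose only a bounded amount of entropy, while any prescribed linear form becomes large on the Lyapunov vector. This is the source of the strict inequalities.

Rapaport's Ledrappier--Young formula \cite{Ra} then reduces the problem to projections of the stationary measure. We estimate these through tangent measures, following Hochman and Shmerkin \cite{HS}, but with Gaussian noise in place of partitions. Lemma \ref{l:HN} is an inequality of Brascamp--Lieb type \cite{BCCT}, proved with a Harder--Narasimhan filtration.

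The cases $\mathfrak{sl}$ and $\mathfrak{sp}$ require Proposition \ref{p:full}. It is a projective counterpart of a theorem of Li, Pan and Zhang \cite{LPZ} on self-affine measures, and for $d=3$ it is in \cite{LPX}. As in \cite{LPZ}, the gain comes from the conditional measures on fibres. Our proof uses a product structure that recalls the one of Einsiedler and Katok \cite{EK}.

The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Proximal representations}\label{s:lie}

From now on $\D$ is as in Theorem A, $V=\R^d$ and $h=h_\D$.

\begin{lema}
Every finite index subgroup of $\D$ is irreducible.
\end{lema}

\begin{proof}
We may assume that the subgroup is normal. Then $V$ is a direct sum of irreducible summands of equal dimension. The attracting line of a proximal element lies in one summand, and its repelling hyperplane contains the others. If $\D$ is convex at $x$, then $x^*$ thus vanishes on all summands but one. These are spanned by points of $\Lambda$, so their sum lies in the line $x$. Since $d\geq3$, there is only one summand.
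\end{proof}

Lift $\D$ and intersect it with the Zariski identity component $G$ of its Zariski closure. This does not change $\Lambda,\Lambda^*,\Lambda_c,h$ or the divergence type. So we assume that $\D$ is Zariski dense in a Zariski connected group $G<\SL(V)$. The group $G$ is semisimple \cite[\S8]{S}. A $G$-invariant bilinear form is unique up to scalars, so the original group preserves it up to scalars.

Fix a Cartan subspace $\mathfrak a\subset\mathfrak g$ and a Weyl chamber $\mathfrak a^+$. Let $\Sigma$ be the restricted roots, $\Pi$ the simple ones, and $\kappa:G\to\mathfrak a^+$ the Cartan projection. Let $(\omega_\theta)_{\theta\in\Pi}$ be the fundamental weights, a basis of the weight lattice of $\Sigma$. We use the following standard facts \cite{Be,BQ}.
\begin{itemize}
\item[-] The group $\D$ acts minimally on $\Lambda$ and on $\Lambda^*$. It contains an element that is proximal in every proximal irreducible representation of $G$.
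\item[-] The Jordan projections of the elements of $\D$ generate a convex cone with non-empty interior. In particular no non-zero linear form is bounded on $\kappa(\D)$.
\item[-] A proximal irreducible representation is determined by its restricted highest weight. For each $\theta\in\Pi$ there is one, $V_\theta$, whose highest weight is a positive multiple of $\omega_\theta$.
\end{itemize}

Let $\chi$ be the highest weight of $V$ and $x_0$ its weight line. The orbit $\F=Gx_0$ is a compact manifold containing $\Lambda$. We choose the Euclidean norm so that $\log\|g\|=\chi(\kappa(g))$, and similarly in the other representations. Put $\Theta=\{\theta\in\Pi:\langle\chi,\theta\rangle\neq0\}$. Then $\chi$ is a combination of the $\omega_\theta$, $\theta\in\Theta$, with positive integer coefficients. For $\theta\in\Pi$, the form $\chi-\theta$ is a weight of $V$ exactly when $\theta\in\Theta$. For a dominant weight $\omega\neq0$ set
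$$\cc(\omega)=\max_{\beta\in\Sigma}\frac{\langle\beta,\omega\rangle}{\langle\omega,\omega\rangle}.$$

\begin{lema}\label{l:lie}\leavevmode
\begin{itemize}
\item[(i)] $\cc(\omega_\theta)\leq2$ for all $\theta\in\Pi$.
\item[(ii)] If $\#\Theta=1$, $V$ is not self-dual and $\mathfrak g\neq\mathfrak{sl}(V)$, then $\cc(\chi)<1$.
\item[(iii)] If $G$ preserves a non-degenerate bilinear form $\bb$ and $\mathfrak g$ is not the full symplectic algebra, then $|\bb(x,y)|\leq C\,d_\P(x,y)^2$ for $x,y\in\F$.
\item[(iv)] If all weights of $V$ other than the highest and the lowest are zero, then $G$ preserves a quadratic form of signature $(1,d-1)$.
\end{itemize}
\end{lema}

\begin{proof}
(i) Let $\beta$ realise $\cc(\omega)$. The number $j=2\langle\omega,\beta\rangle/|\beta|^2$ is a positive integer, and the Cauchy--Schwarz inequality gives $\cc(\omega)\leq2/j$.

(ii) For $\omega=\chi$ the last inequality is strict. Indeed, a multiple of a root is Weyl conjugate to its opposite, which would make $V$ self-dual. So $\cc(\chi)\geq1$ forces $j=1$. The component of $\Sigma$ containing $\Theta$ has a non-trivial opposition involution. It is therefore of type $A_r$, $D_r$ with $r\geq5$ odd, or $E_6$. With $|\beta|^2=2$, the weight $\chi$ is minuscule and $|\chi|^2\leq1$.

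The minuscule weights that are not self-dual have squared norms $i(r+1-i)/(r+1)$ with $2i\neq r+1$, $r/4$ and $4/3$ in the three types. Hence the type is $A_r$ and $i\in\{1,r\}$. The weights of $V$ then form one Weyl orbit of $r+1$ elements, each of multiplicity one, and all their differences are roots. So $\mathfrak g$ contains the off-diagonal elementary matrices, and $\mathfrak g=\mathfrak{sl}(V)$.

(iii) Since $\bb(x_0,x_0)=0$, it suffices by Taylor's formula to show $\bb(x_0,\mathfrak gx_0)=0$. This is automatic if $\bb$ is symmetric. Otherwise $\bb$ is skew, and we identify $\mathfrak{sp}(V)$ with the symmetric square of $V$. If $\bb(x_0,\mathfrak gx_0)\neq0$, then $\mathfrak g$ contains a vector of weight $-2\chi$, which is a multiple of the square of a lowest weight vector. So $u^2\in\mathfrak g$ for all $u\in\F$. The bracket $[u^2,v^2]$ is a non-zero multiple of $\bb(u,v)uv$, and pairs with $\bb(u,v)\neq0$ are Zariski dense in $\F\times\F$. Thus $\mathfrak g$ contains every product $uv$ and equals $\mathfrak{sp}(V)$.

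(iv) Taking traces, the lowest weight is $-\chi$, so there is an invariant form $\bb$. By irreducibility the zero weight space is $V_0=\mathfrak g_{-\chi}x_0$, and $V_0\neq0$ as $d\geq3$. A non-zero $X\in\mathfrak g_{-\chi}$ belongs to an $\mathfrak{sl}_2$-triple for which $x_0$ is primitive of weight $2$. Hence $\bb(Xx_0,Xx_0)=-\bb(x_0,X^2x_0)\neq0$. So $\bb$ is symmetric and is definite on $V_0$, whose orthogonal is a hyperbolic plane.
\end{proof}

\section{Schottky measures}\label{s:schottky}

Let $\mathcal E$ be the family formed by $V$, $V^*$ and the $V_\theta$. Let $\mathcal T$ be the closure of the image of $\D$ in $\prod_{E\in\mathcal E}\P(\End E)$.

\begin{lema}\label{l:R}
There are points $p,q$ at which $\D$ is convex, and $\RR\in\mathcal T$, with the following properties. Each $\RR_E$ has rank one and non-zero trace, $\RR_V=p\otimes q^*$, and $\im\RR_{V^*}=p^*$. Moreover, for all $\g\in\D$ and $y\in\Lambda$,
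$$\max\Big\{\frac{\|q^*\circ\g\|}{\|\g\|},\frac{\|\g^{-1}p\|}{\|\g^{-1}\|}\Big\}\geq c\quad\text{and}\quad\max\{|q^*(y)|,|p^*(y)|\}\geq c.$$
\end{lema}

\begin{proof}
Suppose that $\g_n\to\infty$, $\g_n/\|\g_n\|\to L$ and $\g_n^{-1}/\|\g_n^{-1}\|\to L'$. Then $L'L=0$. Since $\Lambda$ spans $V$, the image of $L$ is spanned by points of $\Lambda$. Dually, the annihilator of $\ker L'$ is spanned by points of $\Lambda^*$. Therefore, if $\D$ is convex at $z$,
\begin{equation}\label{eq:obs}
\im L\subset\ker z^*\quad\Longrightarrow\quad\im L=z\ \text{ and }\ \ker L'=\ker z^*.
\end{equation}

Let $\D$ be convex at $q$. The powers of a suitable element accumulate on a tuple of rank one operators. Multiply this tuple on both sides by elements of $\D$ and pass to a limit. By minimality we obtain a tuple of rank one operators in $\mathcal T$ whose $V$-component is $q\otimes q^*$. By Zariski density, left multiplication by some $f\in\D$ makes all traces non-zero. This gives $\RR$, with $p=fq$.

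Now \eqref{eq:obs} with $z=p$ identifies $\im\RR_{V^*}$. As $q^*(p)\neq0$, the first estimate follows from \eqref{eq:obs} with $z=q$. The second holds by compactness, since $p\neq q$.
\end{proof}

Fix small closed balls $B_E\subset\P(E)$ centred at $\im\RR_E$, and put $B=B_V$. Let $\D_+$ be the semigroup generated by the elements of $\D$ in a small neighbourhood of $\RR$. The generators preserve thin cones around the images of $\RR_E$ and of its transpose, and they have small exterior squares after normalisation. So, as in Tits' proximality criterion \cite{Ti}, all of $\D_+$ lies in any prescribed neighbourhood of $\RR$.

We may thus assume that every $g\in\D_+$ is a $\frac12$-contraction of each $B_E$ into itself. We may also assume that, in each $E$,
\begin{equation}\label{eq:mult}
\|gy\|\geq c\|g\|\quad\text{and}\quad\|gg'\|\geq c\|g\|\,\|g'\|\qquad(g,g'\in\D_+,\ y\in B_E).
\end{equation}
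In particular $\kappa(gg')=\kappa(g)+\kappa(g')+O(1)$ on $\D_+$. The two estimates of Lemma \ref{l:R} become:
\begin{itemize}
\item[(V1)] for $\g\in\D$, either $\|g\g\|\geq c\|g\|\,\|\g\|$ for all $g\in\D_+$, or $\|\g^{-1}y\|\geq c\|\g^{-1}\|$ for all $y\in B$;
\item[(V2)] for $y\in\Lambda$, either $\|gy\|\geq c\|g\|$ for all $g\in\D_+$, or no element of $B_{V^*}$ vanishes at $y$.
\end{itemize}

\begin{defi}
A \emph{Schottky measure} is a probability measure $\mu$ with finite support $S\subset\D_+$, such that $S$ generates a Zariski dense subgroup of $G$ and the sets $gB$, $g\in S$, are pairwise disjoint.
\end{defi}

An infinite word in $S$, with prefixes $w_n$, defines points $x=\bigcap w_nB$ and $x^*=\bigcap w_nB_{V^*}$. The points $x$ form a Cantor set $K$, and $K\subset\Lambda_c$ by \eqref{eq:mult}.

\begin{lema}\label{l:transverse}
If $x,y\in K$ are distinct, then $x^*(y)\neq0$. For $\theta\in\Theta$, the smooth equivariant map $\F\to\P(V_\theta)$ is injective on $K$.
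\end{lema}

\begin{proof}
Every limit of $w_n/\|w_n\|$ has image $x$. If the first alternative of (V2) held at $w_n^{-1}y$ for all $n$, we would get $y=x$. So the second holds for some $n$. Since $w_n^{-1}x^*\in B_{V^*}$, this gives $x^*(y)\neq0$.

The Cartan decompositions of the $w_n$ give $k\in G$ with $x=kx_0$ and $x^*=kx_0^*$, where $x_0^*$ vanishes on all weight spaces but the lowest. The fibre of $\F\to\P(V_\theta)$ through $x_0$ is an orbit of the maximal parabolic subgroup associated to $\theta$. This subgroup preserves the sum of the weight spaces on which $\langle\cdot,\omega_\theta\rangle$ is maximal, and the lowest weight is not among them. Hence the fibre through $x$ lies in $\ker x^*$.
\end{proof}

Let $H(\mu)$ be the Shannon entropy of $\mu$. Let $\lambda\in\mathfrak a^+$ be its Lyapunov vector, and $\lambda_1\geq\dots\geq\lambda_d$ its Lyapunov exponents on $V$. The set $S$ generates a free semigroup. By the law of large numbers, at least $e^{nH(\mu)+o(n)}$ words $w$ of length $n$ satisfy $\log\|w\|=n\lambda_1+o(n)$ and $\log\|w^{-1}\|=-n\lambda_d+o(n)$. Therefore
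\begin{equation}\label{eq:count}
\df(\mu):=h\lambda_1-H(\mu)\geq0\quad\text{and}\quad H(\mu)\leq-h\lambda_d.
\end{equation}
Here $0<h<\infty$, as $\D$ is discrete and contains a free semigroup.

\begin{prop}\label{p:schottky}\leavevmode
\begin{itemize}
\item[(i)] The infimum of $\df(\mu)/\lambda_1$ over Schottky measures is $0$.
\item[(ii)] Let $\D$ be of divergence type and let $\tau\in\mathfrak a^*$ be non-zero. Then there is a sequence of Schottky measures along which $\df(\mu)$ is bounded and $|\tau(\lambda)|\to\infty$.
\end{itemize}
\end{prop}

\begin{proof}
For $A\subset\D$ write $P_A(s)=\sum_{\g\in A}\|\g\|^{-s}$. We only use $0<s\leq h+1$. We begin with three observations.

\emph{(a) Finitely many two-sided translates of $\D_+$ cover $\D$. Hence $P_\D\leq CP_{\D_+}$.} Given non-zero operators $(L_E)$, Zariski density provides $f,f'\in\D$ such that all $\RR_EfL_Ef'\RR_E$ are non-zero. These operators are multiples of $\RR_E$. Replacing $\RR$ by a nearby $u\in\D$, we get $uf\g f'u\in\D_+$ for all $\g$ projectively close to $(L_E)$. We conclude by compactness.

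\emph{(b) Let $S\subset\D_+$ be finite and non-empty, with the sets $gB$ disjoint. Then there is a Schottky measure with
$$H(\mu)\geq s\lambda_1+\log P_S(s)-C,$$
whose Lyapunov vector is within $C$ of the convex hull of $\kappa(S)$.} By \cite[Theorem 3]{Ti}, two elements $a_1,a_2\in\D$ freely generate a Zariski dense subgroup. Put $a_0=1$. Choose $f,f'\in\D$ such that the three points $a_if'p$ are distinct and all $\RR_Efa_if'\RR_E$ are non-zero. For $u\in\D$ close to $\RR$, the elements $u_i=ufa_if'u$ lie in $\D_+$ and the sets $u_iB$ are disjoint. The elements $u_iu_0^{-1}$ generate a Zariski dense subgroup.

Give each $u_ig$, $g\in S$, a mass proportional to $\|g\|^{-s}$. This defines a Schottky measure, and both claims follow from \eqref{eq:mult}.

\emph{(c) If $g,g'\in\D_+$, $\|g\|\leq\|g'\|$ and $gB\cap g'B\neq\emptyset$, then $\|g^{-1}g'\|\leq C\|g'\|/\|g\|$.} Put $\g=g^{-1}g'$. There are $y,y'\in B$ with $\g^{-1}y=ty'$, and $|t|=\|gy\|/\|g'y'\|\leq C$. By (V1), either $\|g'\|\geq c\|g\|\,\|\g\|$, or $\g$ is bounded.

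For (i), let $s<h$. The sums $P_A(s)$ over the annuli $A=\{g\in\D_+:e^n\leq\|g\|<e^{n+1}\}$ are unbounded, by (a). By (c) and discreteness, each $gB$ meets a bounded number of sets $g'B$ from the same annulus. So $P_S(s)$ can be made arbitrarily large in (b), which gives $H(\mu)\geq s\lambda_1$.

For (ii), fix $R>0$. Go through $A=\{g\in\D_+:|\tau(\kappa(g))|\geq R\}$ in order of increasing norm, and select $g$ if $gB$ misses the sets already selected. Let $S$ be the set of selected elements. Call $\g\in\D_+$ \emph{covered} if $\g B$ meets $gB$ for some $g\in S$ with $\|g\|\leq\|\g\|$. All elements of $A$ are covered. By (c), the covered elements contribute at most $CP_S(s)P_\D(s)$ to $P_{\D_+}(s)$.

By (a), $\tau\circ\kappa$ is unbounded on $\D_+$. So there is $g_0\in\D_+$ such that $\g g_0\in A$ whenever $\g\in\D_+\setminus A$. Let $\g$ be uncovered. Then $\g g_0B\subset\g B$ meets $gB$ for some $g\in S$ with $\|\g\|<\|g\|\leq\|\g\|\,\|g_0\|$. By (c), $\g^{-1}g$ lies in a finite set depending only on $R$. Altogether, for $s>h$,
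$$P_\D(s)\leq P_S(s)\big(CP_\D(s)+C_R\big),$$
where $C$ does not depend on $R$. As $s\downarrow h$ we have $P_\D(s)\to\infty$, so $P_S(h)\geq1/C$. Choose a finite subset $S'\subset S$ on which $\tau\circ\kappa$ has constant sign, with $P_{S'}(h)\geq1/(3C)$. Applying (b) to $S'$ and $s=h$, we get $\df(\mu)=O(1)$ and $|\tau(\lambda)|\geq R-O(1)$.
\end{proof}

\section{Stationary measures at small scales}\label{s:tangent}

Fix a Schottky measure $\mu$. In this section and the next, $V$ may be either the given representation or one of the $V_\theta$, $\theta\in\Theta$. The symbols $\chi,\F,B,K,\lambda_i$ refer to this choice. In each case the sets $gK$, $g\in S$, are disjoint and $\dim_HK\leq D$, by Lemma \ref{l:transverse}. Let $\nu$ be the stationary measure on $K$. We view $B$ in an affine chart $\R^m$, where $m=\dim V-1$.

\subsection{The Ledrappier--Young formula}
Let $\omega=(g_i)_{i\in\mathbb Z}$ be independent elements of law $\mu$, and let $T$ be the shift. Put $w_n=g_n\cdots g_1$ and $x(\omega)=\bigcap_n g_0g_{-1}\cdots g_{-n}B$. The point $x(\omega)$ has law $\nu$, it determines $(g_i)_{i\leq0}$, and $x(T^n\omega)=w_nx(\omega)$.

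Let $\ell_0>\dots>\ell_r$ be the distinct Lyapunov exponents. Let $W_k\subset V$ be the space of vectors that grow under $w_n$ at a rate less than $\ell_k$. It depends only on $(g_i)_{i\geq1}$. The space $W_0$ is a hyperplane, and \eqref{eq:mult} gives
\begin{equation}\label{eq:angle}
d_\P(B,\P(W_0))\geq c.
\end{equation}
So the projection $\pi_k:B\to\P(V/W_k)$ is defined. Its fibres are affine. We write $W_{k,x}\subset\R^m$ for the direction of the fibre through $x$.

\begin{teo}[Rapaport {\cite[Theorem 1.3]{Ra}}]\label{t:LY}
There are numbers $0=\delta_0\leq\dots\leq\delta_r=\delta$ such that, almost surely, $\pi_k\nu$ is exact dimensional of dimension $\delta_k$. For $k<r$ and almost every fibre of $\pi_k$, the image under $\pi_{k+1}$ of the conditional measure is exact dimensional of dimension $\delta_{k+1}-\delta_k$. Since the sets $gK$ are disjoint,
\begin{equation}\label{eq:LY}
H(\mu)=\sum_{k=1}^r(\delta_k-\delta_{k-1})(\ell_0-\ell_k)=\sum_{k=0}^{r-1}(\delta-\delta_k)(\ell_k-\ell_{k+1}).
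\end{equation}
\end{teo}

Note that $\delta=\dim\nu$, so $0<\delta\leq D$.

\subsection{Gaussian observations}
For a square integrable random vector $Z$, let $\I(Z)$ be the mutual information between $Z$ and $Z+N$, where $N$ is an independent standard Gaussian vector. If $Z$ has law $\eta$ and $Q$ is a positive semidefinite matrix, put $I_\eta(Q)=\I(Q^{1/2}Z)$. We identify such matrices with quadratic forms. We will use the following facts.
\begin{itemize}
\item[(G1)] $\I$ is concave in the law of $Z$. The difference $\I(Z,Z')-\I(Z)$ is the expected value of $\I$ on the conditional law of $Z'$ given $Z+N$.
\item[(G2)] $\I(Z,Z',Z'')-\I(Z,Z'')\leq\I(Z,Z')-\I(Z)$.
\item[(G3)] $\I(e^sZ)$ differs by $O(1)$ from the entropy of $Z$ for the partition into cubes of side $e^{-s}$. It equals $\delta's+o(s)$ if $Z$ is bounded and its law has exact dimension $\delta'$.
\item[(G4)] $I_\eta$ is continuous, and is $C^2$ on positive definite matrices. If $M$ is the conditional covariance matrix of $Z$ given $Q^{1/2}Z+N$, then
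$$\partial_AI_\eta(Q)=\tfrac12\E\tr(AM),\qquad\partial_A\partial_{A'}I_\eta(Q)=-\tfrac12\E\tr(AMA'M).$$
\end{itemize}
The first three are basic properties of entropy. For (G4) see \cite{GSV,PP}. Since $\E[(\tr QM)^2]\leq\E|N|^4$, the derivatives in (G4) are locally bounded, uniformly in $\eta$.

The first assertion of the next lemma is due to Aishwarya and Li \cite{AL}.

\begin{lema}\label{l:lip}
If $\phi$ is $1$-Lipschitz, then $\I(\phi(Z))\leq\I(Z)$. The function $\eta\mapsto I_\eta(Q)$ is continuous for the quadratic Wasserstein distance.
\end{lema}

\begin{proof}
By (G4), the derivative of $t\mapsto\I(\sqrt{1-t}\,Z_0,\sqrt t\,Z_1)$ is $\frac12\E[\Var Z_1-\Var Z_0]$, where the variances are conditional on the observation. This is non-positive when $Z_1=\phi(Z_0)$. For vectors of the same dimension, its absolute value is at most $\frac12\|Z_0-Z_1\|_2(\|Z_0\|_2+\|Z_1\|_2)$.
\end{proof}

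\subsection{Tangent measures}
Let $Z=x(\omega)$. Let $\eta_s$ be the conditional law of $-N$ given $Y=e^sZ+N$. It is a rescaled translate of the conditional law of $Z$. Since $\E\int|z|^4d\eta_s=\E|N|^4$, the random measures $\eta_s$ are tight in the Wasserstein space, and their second moments are uniformly integrable.

Take $s$ uniform in $[0,L]$. Along a sequence $L\to\infty$, the pair $(Z,\eta_s)$ converges in law to a pair $(x,\eta)$. Write $\Av u=\lim\frac1L\int_0^Lu(s)\,ds$ along this sequence, and $\E_x$ for the expectation given $x$. For $Q\geq\Id$ define
$$\psi_x(Q)=\E_xI_\eta(Q-\Id).$$
A \emph{cylinder} is a set $J=wK$, with $w$ a word in $S$. Let $\nu_J$ be the normalised restriction of $\nu$ to $J$, and let $Z_J$ have law $\nu_J$.

\begin{lema}\label{l:local}
For $\nu$-almost every $x$, the function $\psi_x$ extends to all positive definite matrices so that $\psi_x(e^{2a}Q)=\psi_x(Q)+a\delta$. Let $J$ be a cylinder, and let $\phi$ be a $C^1$ embedding of a neighbourhood of $K$ in a Euclidean space. Then
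\begin{equation}\label{eq:local}
\Av\big[\I(e^s\phi(Z_J))-\I(e^sZ_J)\big]=\int\psi_x\big((d_x\phi)^{\mathsf T}d_x\phi\big)\,d\nu_J(x).
\end{equation}
For $g\in S$, almost every $x$ and all $Q$, writing $g^*Q=Q\circ d_xg$,
\begin{equation}\label{eq:equiv}
\psi_{gx}(Q)=\psi_x(g^*Q)-\psi_x(g^*\Id).
\end{equation}
\end{lema}

\begin{proof}
The cylinder $J$ is at positive distance from $K\setminus J$. So, on the event $Z\in J$, the conditional law of $Z$ given $Y$ gives $J$ a mass that tends to $1$ in probability. Its normalised restriction to $J$ is the conditional law of $Z_J$. Hence the measures $\eta_s$ built from $Z_J$ converge in law to $\eta$ conditioned on $x\in J$. With (G1) and Lemma \ref{l:lip}, this proves \eqref{eq:local} for linear $\phi$ with $\phi^{\mathsf T}\phi\geq\Id$.

If $u(s)=\delta s+o(s)$, then $\Av[u(s+a)-u(s)]=a\delta$. By (G3), the homogeneity relation therefore holds after integration over any cylinder, and so almost everywhere. We use it to extend $\psi_x$. Then \eqref{eq:local} holds for all injective linear maps.

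For general $\phi$, split $J$ into small cylinders $J'$. The observation determines $J'$ with probability tending to $1$, so
$$\I(e^s\phi(Z_J))=\sum_{J'}\nu_J(J')\big[\I(e^s\phi(Z_{J'}))-\log\nu_J(J')\big]+o(1).$$
On each $J'$, distances measured through $\phi$ and through a fixed differential of $\phi$ agree up to a factor $e^{\pm\eps}$. By Lemma \ref{l:lip} and the linear case, \eqref{eq:local} holds up to $O(\eps)$, and $\eps$ is arbitrary.

Finally $g\nu_J=\nu_{gJ}$. Compare \eqref{eq:local} for $Q^{1/2}$ on $gJ$ with \eqref{eq:local} for $Q^{1/2}\circ g$ and for $g$ on $J$. This gives \eqref{eq:equiv} integrated over an arbitrary cylinder.
\end{proof}

\subsection{Fibre dimensions}
For positive semidefinite $A,A'$ with $A+A'$ definite, set
$$\varsigma_x(A,A')=2\,\partial_A\psi_x(A+A')\geq0.$$
By homogeneity, $\varsigma_x$ is unchanged when both arguments are scaled by the same factor, and $\varsigma_x(A,A')+\varsigma_x(A',A)=\delta$. By (G4), $\varsigma_x$ is non-increasing in $A'$. It is therefore non-decreasing in $A$.

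For a subspace $W\subset\R^m$, choose $A$ with kernel $W$ and put
$$f_x(W)=\delta-\lim_{a\to\infty}\tfrac1a\psi_x(\Id+e^{2a}A)=\delta-\sup_{t>0}\varsigma_x(tA,\Id).$$
This does not depend on $A$, because $\psi_x$ is monotone. The function $f_x$ is non-decreasing and upper semicontinuous, with $f_x(0)=0$ and $f_x(\R^m)=\delta$. Moreover
\begin{equation}\label{eq:super}
f_x(W)+f_x(W')\leq f_x(W\cap W')+f_x(W+W').
\end{equation}
To see this, let $A,A',A''$ have kernels $W,W',W+W'$, and put $Q=\Id+tA''$. By (G2),
$$\psi_x(Q+tA+tA')+\psi_x(Q)\leq\psi_x(Q+tA)+\psi_x(Q+tA'),$$
and we let $t\to\infty$.

\begin{lema}\label{l:HS}
Let $\pi$ be a $C^1$ map defined near $K$, with $\pi\nu$ exact dimensional. Then $\delta-\dim\pi\nu\leq\int f_x(\ker d_x\pi)\,d\nu(x)$.
\end{lema}

\begin{proof}
We may assume that the target is Euclidean. For $a>0$, (G2) gives
$$\I(e^{s+a}\pi Z)-\I(e^s\pi Z)\geq\I(e^{s+a}\pi Z,e^sZ)-\I(e^s\pi Z,e^sZ).$$
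Average in $s$, using (G3) and \eqref{eq:local}. With $A_x=(d_x\pi)^{\mathsf T}d_x\pi$, we obtain
$$a\dim\pi\nu\geq\int\big[\psi_x(\Id+e^{2a}A_x)-\psi_x(\Id+A_x)\big]\,d\nu(x).$$
Divide by $a$ and apply Fatou's lemma.
\end{proof}

\begin{lema}\label{l:HN}
For almost every $x$ there are non-zero subspaces $U_i\subset T_x\F$ and numbers $a_i\geq0$ such that $\sum a_i\dim U_i=\delta$ and
$$f_x(W)\leq\sum_ia_i\dim(W\cap U_i)\quad\text{for all }W.$$
\end{lema}

\begin{proof}
Apply Lemma \ref{l:HS} to a map that vanishes on $\F$ and whose differential has kernel $T\F$ along $\F$. This gives $f_x(T_x\F)=\delta$. Then \eqref{eq:super} shows that $f_x(W)=f_x(W\cap T_x\F)$.

Start from $U_0=0$. Until $T_x\F$ is reached, choose $U_{i-1}\subsetneq U_i\subset T_x\F$ so as to maximise
$$b_i=\frac{f_x(U_i)-f_x(U_{i-1})}{\dim U_i-\dim U_{i-1}}.$$
The maximum exists by semicontinuity, and $b_1\geq b_2\geq\dots\geq0$. By \eqref{eq:super} and maximality,
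\begin{align*}
f_x(W\cap U_i)-f_x(W\cap U_{i-1})&\leq f_x\big((W\cap U_i)+U_{i-1}\big)-f_x(U_{i-1})\\
&\leq b_i\big(\dim(W\cap U_i)-\dim(W\cap U_{i-1})\big).
\end{align*}
Sum over $i$ and put $a_i=b_i-b_{i+1}$, with $b_i=0$ after the last step.
\end{proof}

\section{Projections along the Oseledets flag}

We recall two facts on Zariski dense random walks \cite[Theorems 4.28 and 10.9]{BQ}. First, $\lambda$ lies in the interior of $\mathfrak a^+$. Second, in an irreducible representation of $G$, a fixed non-zero vector grows almost surely at the top rate. So, in any representation, a fixed vector $v\neq0$ grows at a rate at least $\varpi(\lambda)$, for every $\varpi$ in the convex hull of the weights of the submodule generated by $v$.

A $j$-dimensional subspace $U\subset T_x\P(V)$ corresponds to a subspace $\widehat U\subset V$ of dimension $j+1$ containing $x$. One has $\dim(W_{k,x}\cap U)=\dim(W_k\cap\widehat U)$. A basis of $\widehat U$ adapted to the flag $(W_k)$ shows that $\wedge^{j+1}\widehat U$ grows at a rate at most
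\begin{equation}\label{eq:growth}
(j+1)\lambda_1-\sum_{k=0}^{r-1}(\ell_k-\ell_{k+1})\dim(W_{k,x}\cap U).
\end{equation}

\begin{prop}\label{p:max}
If $\chi$ is a multiple of a fundamental weight $\omega_\theta$, then
$$H(\mu)\leq\cc(\chi)\,\delta\lambda_1\quad\text{and}\quad\delta_1\geq\delta/m.$$
\end{prop}

\begin{proof}
Fix $x$ and $U\subset T_x\F$ of dimension $j\geq1$. To study the module generated by $\wedge^{j+1}\widehat U$, we may translate $x$ to $x_0$, so that $\widehat U\subset\mathfrak gx_0$.

This module has a weight $(j+1)\chi-\beta_1-\dots-\beta_j$ with $\beta_i\in\Sigma$. Averaging over the stabiliser of $\chi$ in the Weyl group is the orthogonal projection onto $\R\chi$. So $\wedge^{j+1}\widehat U$ grows at a rate at least $(j+1-j\cc(\chi))\lambda_1$. By \eqref{eq:growth}, almost surely
$$\sum_k(\ell_k-\ell_{k+1})\dim(W_{k,x}\cap U)\leq\cc(\chi)\lambda_1\dim U.$$
The flag $(W_k)$ is independent of $x$, so this applies to the spaces $U_i$ of Lemma \ref{l:HN}. With \eqref{eq:LY} and Lemma \ref{l:HS} we get
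$$H(\mu)\leq\E\sum_k(\ell_k-\ell_{k+1})f_x(W_{k,x})\leq\cc(\chi)\,\delta\lambda_1.$$

Now let $j=1$. By taking a weight component and applying positive root vectors, we find in the module a vector $x_0\wedge v\neq0$, where $v$ is a weight vector that all positive root spaces send into $x_0$. Some simple root space does not annihilate $v$, so $v$ has weight $\chi-\theta$. Thus $\wedge^2\widehat U$ grows at a rate at least $(2\chi-\theta)(\lambda)=\ell_0+\ell_1$. It follows that a fixed line is almost surely not contained in $W_{1,x}$. Hence
$$\delta-\delta_1\leq\E f_x(W_{1,x})\leq\delta(1-1/m),$$
because $\dim U_i-1\leq(1-1/m)\dim U_i$.
\end{proof}

\begin{prop}\label{p:full}
If $V=\R^d$ and $\mathfrak g$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$, then $r=d-1$ and $\delta_k=\min\{k,\delta\}$ for all $k$.
\end{prop}

\begin{proof}
The spectrum is simple because $\lambda$ is regular. So the increments $\delta_{k+1}-\delta_k$ are at most $1$. Fix $k\geq1$ with $\delta_{k+1}>\delta_k$. It suffices to prove $\delta_k\geq k$.

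Write $W=W_{k,x}$. Let $F\subset\R^m$ be the sum of the $k$ least contracted Oseledets directions of the cocycle $d_xw_n$. It depends only on $x$, and $\R^m=F\oplus W$ almost surely. Let $A$ and $A'$ be the squared norms of the components in $F$ and in $W$.

We will use the following fact.
\begin{equation}\label{eq:generic}
\text{For fixed $x$ and fixed $U$ of dimension $k$, almost surely $W\cap U=0$.}
\end{equation}
Indeed, a Borel subgroup of $G(\mathbb C)$ stabilises only one subspace of $\mathbb C^d$ in each dimension. By Borel's fixed point theorem, the closure of the orbit of $\widehat U$ contains that subspace. So $\wedge^{k+1}\widehat U$ grows at the rate $\lambda_1+\dots+\lambda_{k+1}$, which gives \eqref{eq:generic}.

\smallskip
\emph{Step 1: almost surely $\widetilde\eta=e^{|z|^2/2}\eta$ is a product measure on $F\oplus W$.} Here $W_k$ is independent of $(x,\eta)$. Put $\varsigma_t(\omega)=\varsigma_x(tA,A')$, a non-decreasing function of $t$ with values in $[0,\delta]$.

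The pullbacks by $w_n$ of the forms $A$ and $A'$ at $T^n\omega$ are, respectively, at least $a_nA$ and at most $a_n'A'$, where $a_n/a_n'\to\infty$. By \eqref{eq:equiv} and monotonicity,
$$\liminf_n\varsigma_t(T^n\omega)\geq\sup_{t'}\varsigma_{t'}(\omega).$$
Fatou's lemma and the invariance of the measure give $\E\varsigma_t\geq\E\sup_{t'}\varsigma_{t'}$. So $\varsigma_t$ is almost surely constant in $t$. Therefore $\partial_A\partial_{A'}\psi_x$ vanishes at $3(A+A')$.

The form $Q=3(A+A')-\Id$ is positive definite. By (G4), $\E_x\E\tr(AMA'M)=0$, where $M$ is the covariance matrix of the probability measure proportional to $e^{\langle y,z\rangle-Q(z)/2}d\eta(z)$. Given $\eta$, the parameter $y$ has a positive density. So, for almost every $\eta$ and for all $y$, the components in $F$ and $W$ are uncorrelated under this measure. In other words, the mixed derivatives of the logarithm of the Laplace transform of $e^{-Q/2}\eta$ vanish. Hence $e^{-Q/2}\eta=e^{-3(A+A')/2}\widetilde\eta$ is a product measure, and so is $\widetilde\eta$.

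\smallskip
\emph{Step 2: almost surely $\eta$ is not supported on one coset of $F$.} Put $s_n=\log\|w_n\|-\log\|w_n|_{W_k}\|$. Draw $x'$ from the conditional measure of $\nu$ on the fibre of $\pi_k$ through $x=x(\omega)$. As $\delta_{k+1}>\delta_k$, Theorem \ref{t:LY} shows that $x'$ is almost surely spanned by $x+u$ with $u\in W_k\setminus W_{k+1}$.

By \eqref{eq:mult} and \eqref{eq:angle}, $\|u\|\leq C$ and $|w_nx-w_nx'|$ is comparable to $\|w_nu\|/\|w_n\|$. Moreover $W_k=\R u\oplus W_{k+1}$, and $W_{k+1}$ grows more slowly than $u$. So there is an almost surely positive random variable $\zeta$ such that
\begin{equation}\label{eq:zeta}
\zeta\leq e^{s_n}|w_nx-w_nx'|\leq C\quad\text{for all }n\geq0.
\end{equation}

The sequence $s_n(T^{-n}\omega)$ starts at $0$, has increments bounded by a constant $C_0$, and grows at the positive linear rate $\lambda_1-\lambda_{k+2}$. Let $n(s)$ be the first index at which it is at least $s$. Perform the above construction at $T^{-n}\omega$ for every $n$, and select $n=n(s)$. Then $w_nx$ becomes $Z=x(\omega)$. Let $Z'$ be the corresponding point $w_nx'$.

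The event $n(s)=n$ depends only on $(g_i)_{i>-n}$. Given these elements, $x$ and $x'$ both have law $\nu$. Hence $Z'$ has the same law as $Z$.

The vector $v_s=e^s(Z'-Z)$ lies in $W_{k,Z}$, and $|v_s|\leq C$. Each $n$ is selected for a set of $s$ of length at most $C_0$, and $n(L)\leq CL$ with probability tending to $1$. So \eqref{eq:zeta} gives
$$\limsup_{L\to\infty}\frac1L\int_0^L\Prob(|v_s|<\eps)\,ds\leq CC_0\Prob(\zeta<e^{C_0}\eps).$$
Along a subsequence, $(Z,W_k,\eta_s,N,v_s)$ therefore converges in law to $(x,W_k,\eta,N,v)$, with $v\in W_{k,x}\setminus\{0\}$ almost surely. In particular $v\notin F$.

The conditional law of $-N$ given $\eta$ is $\eta$, so $-N$ lies in the support of $\eta$. We also have $Y=e^sZ'+(N-v_s)$. Given $(Z,Z')$, the law of $N-v_s$ has a density with respect to the standard Gaussian that is bounded in $L^2$. Since $Z'$ has law $\nu$, every bounded continuous $\varphi\geq0$ satisfies
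$$\E\varphi(\eta_s,v_s-N)\leq C\big(\E\varphi(\eta_s,-N)^2\big)^{1/2}.$$
This inequality passes to the limit. It shows that the law of $(\eta,v-N)$ is absolutely continuous with respect to that of $(\eta,-N)$. So the support of $\eta$ contains two points whose difference is $v$.

\smallskip
\emph{Step 3: conclusion.} Fix a typical pair $(x,\eta)$. Disintegrate $\widetilde\eta$ into measures $\widetilde\eta_y$ on the cosets $y\in\R^m/F$. By Steps 1 and 2 and Fubini's theorem, for almost every $y$ there is $y'\neq y$ with the following property. For almost every $W$, the measure $\widetilde\eta_{y'}$ is proportional to the translate of $\widetilde\eta_y$ by the vector $v_W\in W$ that lifts $y'-y$.

The translations that preserve $\widetilde\eta_y$ up to a scalar form a closed subgroup of $F$. It contains $v_W-v_{W'}$ for almost all $W,W'$. If this subgroup were proper, it would lie in countably many affine hyperplanes of $F$. With positive probability $v_W$ would then lie in a fixed affine subspace of dimension $k-1$, and this contradicts \eqref{eq:generic}.

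So the subgroup is $F$, and $\widetilde\eta_y$ is Lebesgue measure times the exponential of an affine function. Thus the conditional measures of $\eta$ on the cosets of $F$ are Gaussian with identity covariance. Concavity in (G1) yields $I_\eta(e^{2a}A)\geq\frac k2\log(1+e^{2a})$, so $f_x(W)\leq\delta-k$. Lemma \ref{l:HS} now gives $\delta_k\geq k$.
\end{proof}

\section{Proof of Theorem A}

We return to $V=\R^d$ and put $\Phi=\max\{D,2D-d+2\}$. The same estimate will serve for both theorems.

\begin{prop}\label{p:main}
There are $\eps\geq0$, $C>0$ and a non-zero $\tau\in\mathfrak a^*$ such that every Schottky measure satisfies
\begin{equation}\label{eq:main}
(h-\Phi)\lambda_1+\eps|\tau(\lambda)|\leq C\df(\mu).
\end{equation}
One can take $\eps>0$ unless one of (i)--(iii) in Theorem B holds. One can replace $\Phi$ by $D$ unless $\mathfrak g$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$.
\end{prop}

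\begin{proof}
In the first three cases we show that $H(\mu)\leq D\lambda_1-\eps|\tau(\lambda)|$, which is enough.

\smallskip
\emph{First case: $\Theta$ contains two roots $\theta\neq\theta'$.} Apply Proposition \ref{p:max} to $V_\theta$. The product $\cc(\omega)\omega$ is unchanged when $\omega$ is scaled, so Lemma \ref{l:lie}(i) gives $H(\mu)\leq2D\omega_\theta(\lambda)$. The same holds for $\theta'$. Since $\omega_\theta+\omega_{\theta'}\leq\chi$ on $\mathfrak a^+$,
$$H(\mu)\leq D\lambda_1-D\,|(\omega_\theta-\omega_{\theta'})(\lambda)|.$$

\smallskip
\emph{Second case: $\Theta=\{\theta\}$, $V$ is not self-dual and $\mathfrak g\neq\mathfrak{sl}(V)$.} By Proposition \ref{p:max} and Lemma \ref{l:lie}(ii), we can take $\tau=\chi$ and $\eps=D(1-\cc(\chi))>0$.

\smallskip
\emph{Third case: $\Theta=\{\theta\}$, $V$ is self-dual and $\mathfrak g\neq\mathfrak{sp}(V)$.} Let $\bb$ be the invariant form. For $x\in K$, the form $x^*$ is proportional to $\bb(x,\cdot)$. The spectrum is symmetric and $d\geq3$, so $\ell_1=\lambda_2\geq0$.

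Suppose that $\ell_{k+1}<0$, and let $x,y\in K$ lie in the same fibre of $\pi_k$. Then $y$ is spanned by $x+u$ with $u\in W_k$. By Lemma \ref{l:lie}(iii) and \eqref{eq:mult},
$$|\bb(x,y)|=|\bb(w_nx,w_ny)|\leq C\|w_n\|^2d_\P(w_nx,w_ny)^2\leq C\|w_nu\|^2\to0.$$
So $x=y$ by Lemma \ref{l:transverse}. Thus $\pi_k$ is injective on $K$, and $\delta_{k+1}=\delta_k$ by Theorem \ref{t:LY}. Negative exponents therefore do not contribute to \eqref{eq:LY}. With Proposition \ref{p:max} we find
$$H(\mu)\leq\delta\lambda_1-\delta_1\lambda_2\leq\delta\Big(\lambda_1-\frac{\lambda_2}{d-1}\Big)\leq D\lambda_1-\frac D{d-1}\lambda_2.$$

Here $\lambda_2=(\chi-\theta)(\lambda)$. If $\chi\neq\theta$, take $\tau=\chi-\theta$. If $\chi=\theta$, every weight other than $\chi$ is non-positive on $\mathfrak a^+$. By symmetry, every weight other than $\pm\chi$ is then zero. Lemma \ref{l:lie}(iv) shows that (i) holds, and we take $\eps=0$.

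\smallskip
\emph{Fourth case: $\mathfrak g$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$.} Let $t_k(s)=\min\{k,s\}-\min\{k-1,s\}$ and $t_k=t_k(D)$. By \eqref{eq:LY}, Proposition \ref{p:full} and $\delta\leq D$,
\begin{equation}\label{eq:lyap}
H(\mu)\leq D\lambda_1-\sum_{k=1}^{d-1}t_k\lambda_{k+1}.
\end{equation}
Put $\tau_0=\lambda_2+\dots+\lambda_{d-1}=-\lambda_1-\lambda_d$. If $D\leq d-2$, then $t_{d-1}=0$, and Chebyshev's identity gives
$$\sum_kt_k\lambda_{k+1}=\frac1{d-2}\Big(D\tau_0+\sum_{1\leq j<k\leq d-2}(t_j-t_k)(\lambda_{j+1}-\lambda_{k+1})\Big).$$
All terms of the last sum are non-negative. If $D\geq d-2$, the right-hand side of \eqref{eq:lyap} equals $\Phi\lambda_1-(d-1-D)\tau_0$. In both ranges,
$$H(\mu)\leq\Phi\lambda_1-\eps_0\tau_0,\qquad\eps_0=\min\Big\{\frac D{d-2},\,d-1-D\Big\}.$$

Let $\mathfrak g=\mathfrak{sl}(V)$. Then $\tau_0$ is a non-zero linear function of $\lambda$. By \eqref{eq:count} we have $h\tau_0\geq-\df(\mu)$, so $\tau_0\geq|\tau_0|-2\df(\mu)/h$. This proves \eqref{eq:main} with $\eps=\eps_0$, which is positive unless $D=d-1$.

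Let $\mathfrak g=\mathfrak{sp}(V)$. Then $\tau_0=0$, so \eqref{eq:main} holds with $\eps=0$. If $D<d-2$, then $t_1>t_{d-2}$, because $d\geq4$. Keeping the term $(j,k)=(1,d-2)$ above gives
$$H(\mu)\leq D\lambda_1-\frac{2(t_1-t_{d-2})}{d-2}\lambda_2,$$
and $\lambda_2\geq0$ is a non-zero linear function of $\lambda$.
\end{proof}

Divide \eqref{eq:main} by $\lambda_1$ and apply Proposition \ref{p:schottky}(i). This gives $h\leq\Phi$, and $h\leq D$ outside the fourth case. Theorem A is proved.\qed

\section{Proof of the rigidity statements}

\subsection*{Theorem B}
Suppose that none of (i)--(iii) holds, so that $\eps>0$ in \eqref{eq:main}. Proposition \ref{p:schottky}(ii) provides a Schottky measure with $\eps|\tau(\lambda)|>C\df(\mu)$. Then \eqref{eq:main} gives $h<\Phi$.

For the converse, let $\sigma_1\geq\dots\geq\sigma_d$ be the singular values of $\g$. In a suitable orthonormal basis, a unit vector $x$ with $\|\g\|\,\|\g^{-1}x\|\leq R$ has coordinates $|x_j|\leq R\sigma_j/\sigma_1$. So the set of these $x$ has $s$-dimensional Hausdorff content at most $C_R\,\varphi^s(\g)$, where
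$$\varphi^s(\g)=\prod_{k=1}^{d-1}(\sigma_{k+1}/\sigma_1)^{t_k(s)}.$$
It follows that
\begin{equation}\label{eq:cover}
\sum_{\g\in\D}\varphi^s(\g)=\infty\quad\text{for all }s<D.
\end{equation}
In each of the cases (i)--(iii), $\varphi^D(\g)$ is comparable to $\|\g\|^{-\Phi}$. Also $\varphi^s(\g)\leq\varphi^D(\g)\|\g\|^{d(D-s)}$, since $\sigma_1/\sigma_d\leq\sigma_1^d$. Hence $h\geq\Phi$, and Theorem A gives equality.\qed

\subsection*{Corollaries \ref{cor:domain} and \ref{cor:convex}}
Suppose that $\D$ preserves a properly convex domain. Then $D\leq d-2$, which excludes (iii). Assume that (ii) holds, with symplectic form $\bb$. Choose pairwise non-orthogonal $x,y,z\in\Lambda$, and lift them to the closed convex cone over the domain. The forms $\bb(x,\cdot)$, $\bb(y,\cdot)$, $\bb(z,\cdot)$ lie in $\Lambda^*$, so each has constant sign on this cone. The three numbers
$$\bb(x,y)\bb(x,z),\qquad\bb(y,z)\bb(y,x),\qquad\bb(z,x)\bb(z,y)$$
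are then positive. Their product is negative by skew-symmetry, a contradiction.

If $\Hil_\D=D$ and the corresponding series diverges there, then $h_\D=D$ by Theorem A. The group $\D$ is also of divergence type, because its series dominates the other one. Both corollaries now follow from Theorems A and B, together with \S\ref{ss:anosov} and \S\ref{ss:domain}.\qed

\subsection*{Proposition \ref{prop:example}}
Let $\bb$ have signature $(1,d-1)$. Let $\D_0$ be the commutator subgroup of a Zariski dense Schottky group of rank $3$ in $\SO(\bb)$. It is irreducible, its exponent $h_0$ is less than $d-2$, and its Poincar\'e series converges at $h_0$ \cite{Re}. Choose distinct points $p,q$ inside a fundamental domain for its action on the domain of discontinuity. Then $|\bb(x,\g y)|\geq c\|\g\|$ for $x,y\in\{p,q\}$ and $\g\in\D_0\setminus\{1\}$.

Let $u\in\PGL(d,\R)$ act by $t$ on $p$, by $1$ on $\{p,q\}^\perp$ and by $t^{-2}$ on $q$. Put $\D=\langle\D_0,u\rangle$. For large $t$, every non-zero power of $u$ is projectively close to $p\otimes\bb(q,\cdot)$ or to $q\otimes\bb(p,\cdot)$. By ping-pong, a reduced word $w=\g_1\cdots\g_n$ in $\D_0*\langle u\rangle$ satisfies $\|w\|\geq c^n\prod\|\g_i\|$, with $c$ independent of $t$. Since $\sigma_1\sigma_2$ is submultiplicative,
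$$\frac{\sigma_2}{\sigma_1}(w)\leq\prod_ic^{-2}\frac{\sigma_2}{\sigma_1}(\g_i).$$
For large $t$, the series $\sum_w(\sigma_2/\sigma_1)(w)^{h_0}$ is therefore dominated by a convergent geometric series. So $\D$ is discrete. The covering estimate \eqref{eq:cover}, which holds for any discrete group, gives $D\leq h_0\leq h_\D$.

Every point of $\D p$ has the form $\g y$, with $\g\in\D_0$ and $y$ close to $p$ or $q$. So $\Lambda$ is uniformly close to the quadric of $\bb$, and it misses $\P(\{p,q\}^\perp)$. Under the iterates of $u^{-1}$, a point of $\P(p^\perp)$ other than $p$ converges to $\P(\{p,q\}^\perp)$. Hence $\Lambda\cap\P(p^\perp)=\{p\}$. The same argument applies to the dual action, so $\D$ is convex at $p$.

Theorem A now gives $h_\D=D=h_0$. The eigenvalues of $u$ show that it is not conjugate into $\PO(1,d-1)$.\qed

\subsection*{Proposition \ref{prop:cat}}
By \eqref{eq:S} and $\Hil_\rho\leq h_\rho$, either hypothesis gives $\alpha_\rho h_\rho=h_\G$. Sambarino shows that this implies $\lambda_1(\rho\g)=\alpha_\rho|\g|$, and that $\alpha_\rho|\g|\leq(\lambda_1-\lambda_2)(\rho\g)$ always holds \cite[\S\S6--7]{S}. Thus $\lambda_2(\rho\g)\leq0$. Applying this to $\g^{-1}$ gives $\lambda_{d-1}(\rho\g)\geq0$.

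So every weight other than the highest and the lowest vanishes on the Jordan projections of $\rho\G$. These span $\mathfrak a$, and Lemma \ref{l:lie}(iv) applies.\qed

\end{document}
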